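\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\ee}{\mathfrak e}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Asl}{Asl}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Aging of the Glauber dynamics of the $p$-spin model at fixed $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
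\keywords{aging, spin glasses, Glauber dynamics, arcsine law, cavity method}

\begin{abstract}
We study the heat-bath Glauber dynamics of the Ising $p$-spin glass on time scales $e^{\gamma N}$. The inverse temperature $\beta$ is arbitrary, and $\gamma$ ranges over any compact part of the interval in which the Random Energy Model ages. We prove that for every sufficiently large \emph{fixed} $p$, and all $\gamma$ outside a set whose measure vanishes as $N\to\infty$, the clock process is asymptotically a stable subordinator and the two-time overlap correlation function obeys the arcsine law. The errors vanish as $N\to\infty$; no limit in $p$ is taken. The stable index is deterministic and close to $\gamma/\beta^2$. The energy barriers of the model are unknown, and we do not compute them. The power law of the trapping times is derived from Liouville's theorem, by moving the cavity field of one spin into the complex plane.
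\end{abstract}
\maketitle

\section{Introduction and results}

The longer a spin glass has been left at low temperature, the more slowly it changes. Bouchaud and Dean \cite{Bou92,BD95} explained this \emph{aging} by a model in which the system hops between traps with independent, power-law distributed lifetimes. The probability of finding it in the same trap at two large times is then given by an arcsine law. A long line of work has aimed at deriving this picture from the spin-flip dynamics of an actual spin glass.

The first results concerned random hopping dynamics, a time change of simple random walk whose trajectory ignores the energy. Aging was proved for the Random Energy Model (REM) in \cite{BBG03,BC08} and for the $p$-spin model by Ben Arous, Bovier and \v Cern\'y \cite{BBC08}; see \cite{BG13,BG12} for quenched results and for shorter time scales. The authors of \cite{BBC08} raised the question of the heat-bath and Metropolis dynamics, whose trajectories do feel the energy. For the REM, where the energies are independent, there are now results of Mathieu and Mourrat \cite{MM15} on weakly asymmetric dynamics, and of \v Cern\'y and Wassmer \cite{CW17} and Gayrard \cite{Gay19} on Metropolis dynamics. The $p$-spin case is left open in \cite{CW17}. For it one has lower bounds on the mixing time \cite{BJ18,KW26} and numerical studies \cite{SC19}. In this paper we prove the arcsine law for the heat-bath dynamics of the $p$-spin model.

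We begin with the model. Let $\Sigma=\{-1,1\}^N$ and $R(\sigma,\tau)=N^{-1}\sum_i\sigma_i\tau_i$. Given independent standard normal couplings $J$ with law $\PP$, put
\[
H(\sigma)=N^{-(p-1)/2}\sum_{i_1,\dots,i_p=1}^N J_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p},\qquad w(\sigma)=e^{\beta H(\sigma)} .
\]
Thus $\EE[H(\sigma)H(\tau)]=NR(\sigma,\tau)^p$. The \emph{Glauber dynamics} $X$ jumps from $\sigma$ to each neighbor $\sigma'$ at rate $w(\sigma')/(w(\sigma)+w(\sigma'))$. It starts from a fixed configuration $o$, and $P_o$ is its law given $H$. It is reversible with respect to $w$, with conductances
\[
c(\sigma,\sigma')=\big(w(\sigma)^{-1}+w(\sigma')^{-1}\big)^{-1}.
\]
Adapting \cite{CW17}, we write $X$ as a time change of a fast chain. Let $a=e^{-N^{2/3}}$ and $m=w/(a+w)$, and let $Y$ be the chain with rates $c(\sigma,\sigma')/m(\sigma)$ started from $o$. Then $X=Y\circ A_N^{-1}$, where
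\[
A_N(t)=\int_0^t\frac{w}{m}(Y(s))\,ds
\]
is the \emph{clock process}. Let $\mathcal V_\alpha$ be the subordinator with $E e^{-\theta\mathcal V_\alpha(t)}=e^{-t\theta^\alpha}$.

Throughout the paper we fix $\beta>0$, $\varepsilon\in(0,1/2)$ and a compact interval
\begin{equation}\label{e:range}
I\subset\big(0,\ \beta\min(\beta,\sqrt{2\log2})\big).
\end{equation}
The right-hand side is the range of exponential time scales on which the REM ages.

\begin{theorem}\label{t:clock}
There is $p_0=p_0(\beta,I,\varepsilon)$ such that the following holds for every fixed $p\ge p_0$. There are deterministic functions $\alpha_N,r_N$ on $I$ and deterministic sets $I_N\subset I$ with $\mathrm{Leb}(I\setminus I_N)\to0$ such that:
\begin{enumerate}
\item[(i)] for large $N$, $\alpha_N$ takes its values in a fixed compact subset of $(0,1)$, and $|\alpha_N(\gamma)-\gamma/\beta^2|\le\varepsilon$ on $I$;
\item[(ii)] if $\gamma_N\in I_N$, then along any subsequence on which $\alpha_N(\gamma_N)\to\alpha$, the law given $H$ of
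\[
e^{-\gamma_NN}A_N\big(t\,r_N(\gamma_N)\big),\qquad t\ge0,
\]
converges in $\PP$-probability to the law of $\mathcal V_\alpha$, for the Skorokhod $M_1$-topology.
\end{enumerate}
\end{theorem}

Our main result concerns the spins themselves. For $\rho\in[\varepsilon,1-\varepsilon]$ let
\[
C_N^\gamma(t,s)=P_o\Big[\big|R\big(X(te^{\gamma N}),X((t+s)e^{\gamma N})\big)\big|\ge\rho\Big],
\]
and let $\Asl_\alpha(x)=\frac{\sin\alpha\pi}{\pi}\int_0^xu^{\alpha-1}(1-u)^{-\alpha}du$.

\begin{theorem}\label{t:aging}
For every fixed $p\ge p_0$, every $\rho\in[\varepsilon,1-\varepsilon]$ and all $t,s>0$,
\[
\lim_{N\to\infty}\ \sup_{\gamma\in I_N}\EE\Big|C_N^\gamma(t,s)-\Asl_{\alpha_N(\gamma)}\Big(\frac t{t+s}\Big)\Big|=0 .
\]
\end{theorem}

\begin{remark}
The proof shows that the system also ages on the exceptional time scales. For \emph{every} sequence $\gamma_N\to\gamma$ in $I$, the clock converges along subsequences to a subordinator with Laplace exponent $\int\theta^\alpha\pi(d\alpha)$. Here $\pi$ is a deterministic probability measure on a compact subset of $(0,1)$ within distance $\varepsilon$ of $\gamma/\beta^2$. The function $C_N^{\gamma_N}(t,s)$ then converges to the probability that the range of this subordinator misses $[t,t+s]$. The set $I_N$ only removes scales at which several exponents might coexist.
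\end{remark}

Some questions remain open. We do not show that $\alpha_N$ converges, and we give no value for $p_0$. Our argument uses that the rates are analytic in $H$, so it does not cover the Metropolis rule.

Let us describe the difficulty. At fixed $p$, a trap is a valley of radius proportional to $N$. Its lifetime is $Zg$, where $Z$ is its Gibbs weight and $g$ is an effective resistance through the surrounding landscape. Even the exponential order of $g$ is unknown, and $g$ is correlated with $Z$. Making the valley deeper changes $\log g$ by a small fraction of the change in $\log Z$. This gives an approximate power law for the lifetimes, but it does not exclude log-periodic oscillations around it. Nor does it exclude that a process leaving one deep trap is led to another one with small positive probability. Either effect would survive the limit $N\to\infty$.

We remove both with one argument. Add a field $b$ to a single spin, by shifting its couplings in the direction of the trap. This multiplies $Z$ by $\cosh(t+rb)/\cosh t$, where $t$ is the cavity field of the spin and $r$ is close to $1$. This factor has a complex zero. The surroundings of the trap feel only a fraction of the field, so they depend analytically on $b$ in a disc containing that zero. It follows that certain transforms of the lifetime distribution, which a priori have a branch cut, are entire. They are also bounded, hence constant. In the limit, therefore, the lifetimes follow an exact power law given the macroscopic type of the trap, and they are independent of what the process does after it leaves. A convexity argument shows that only one exponent occurs on most time scales. Extracting structure from invariance under a perturbation, for most values of a parameter, is in the spirit of stochastic stability \cite{AC98}.

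Section~\ref{s:trap} describes a single trap. Section~\ref{s:comp} contains the argument just outlined. It uses two propositions, which are proved in Sections~\ref{s:bottom} and~\ref{s:complex}. The theorems are proved in Section~\ref{s:final}.

\section{Behavior of a single trap}\label{s:trap}

Fix a compact interval $I'$ that satisfies \eqref{e:range} and contains $I$ in its interior. For $\gamma\in I'$ put
\[
\lambda=e^{-\gamma N},\qquad E=\gamma/\beta,\qquad \alpha_0=\gamma/\beta^2 .
\]
All estimates are uniform in $\gamma\in I'$. Constants $c,C>0$ without subscripts depend only on $\beta,I,I',\varepsilon$. We choose
\[
\eta=2^{-K},\qquad \chi,\qquad \delta,\qquad 1/p
\]
in this order, each sufficiently small given the preceding ones, and then let $N\to\infty$. A sequence $\gamma_N$ is \emph{admissible} if $\dist(\gamma_N,I)\to0$. Replacing $\lambda$ by $\theta\lambda$, with $\theta>0$ fixed, preserves admissibility.

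If $p$ is even, then $H$ is even. In that case we identify $\sigma$ with $-\sigma$ and work on the quotient graph, still denoted by $\Sigma$. The law of $H$ is invariant under permutations and sign changes of the coordinates.

\subsection{The electrical network}
Let $LF(\sigma)=\sum_{\sigma'}c(\sigma,\sigma')(F(\sigma)-F(\sigma'))$ and $\cE(F)=\langle F,LF\rangle=\sum_ec_e(\nabla_eF)^2$. Put $\kappa=e^{-N^{3/4}}$. Link every $\sigma$ to a \emph{source} at potential $1$ by the conductance $\kappa m(\sigma)$, and to the \emph{ground} by the conductance $\lambda w(\sigma)$. The effective conductance between source and ground is
\begin{equation}\label{e:Psi}
\Psi(\lambda)=\min_F\Big\{\cE(F)+\kappa\sum m(1-F)^2+\lambda\sum wF^2\Big\}.
\end{equation}
It will turn out to be the Laplace exponent of the clock. Define
\begin{gather*}
G=(L+\kappa m)^{-1},\qquad G_\lambda=(L+\kappa m+\lambda w)^{-1},\qquad g_x=G(x,x),\\
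f=G_\lambda(\kappa m),\qquad V=1-f,\qquad q=\lambda wf .
\end{gather*}
The minimizer in \eqref{e:Psi} is $f$, and $0\le f\le1$. We have
\begin{equation}\label{e:basic}
V=Gq,\qquad \Psi=\sum q=\kappa\sum mV\ge\langle q,Gq\rangle,\qquad G(\kappa m)=1,
\end{equation}
and $0\le G_\lambda(x,z)\le G(x,z)\le g_x\le1/(\kappa m(x))$.

Write $p-1=2\ell K+j$ with $0\le j<2K$. Let $\Upsilon_x=R(\cdot,x)^{2\ell}$ and
\[
D_x=\{\Upsilon_x\ge1/2\},\qquad D_x^+=D_x\cap\{R(\cdot,x)^p>0\},\qquad \widehat D_x=\{|R(\cdot,x)|^p\ge\delta\}.
\]
The set $D_x^+$ is a Hamming ball around $x$. Off $D_x$ we have $|R(\cdot,x)|^{p-1}\le\eta$. Since $p$ is large, $|R(\cdot,x)|^p\ge\eta/2$ on all edges meeting $D_x$, $|\widehat D_x|\le e^{\delta N}$, and $D_x\cap D_z=\emptyset$ whenever $z\notin\widehat D_x$. Set
\[
Z_x=\sum_{D_x}w,\qquad U_x=\lambda Z_xg_x,\qquad y_x=\frac1{1+U_x},\qquad k_x=\lambda w(x)y_x,\qquad S(\lambda)=\sum_xk_x .
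\]
Thus $U_x$ is the lifetime of the trap at $x$ in units of $e^{\gamma N}$, and $k$ is what $q$ would be if different traps did not interact.

To measure the interaction, remove the links from $D_x$ to the ground. Let $G^\circ,f^\circ$ be the resulting versions of $G_\lambda,f$, and put $g_x^\circ=G^\circ(x,x)$ and $v_x=1-f^\circ(x)$. Then $0\le v_x\le V(x)$.

A superscript $\varphi$ means that $\beta H$ is replaced by $\beta H+\varphi$, and $\partial_\varphi$ is the corresponding derivative at $0$. For a link $e$ of any of the three kinds,
\begin{equation}\label{e:ae}
\partial_\varphi\log c_e=\sum_{\sigma\in e}a_e(\sigma)\varphi(\sigma),\qquad a_e\ge0,\quad\sum_\sigma a_e(\sigma)\le1 .
\end{equation}
Hence the logarithms of $g_x,g^\circ_x,Z_x,k_x,S$ have derivatives bounded by $3\|\varphi\|_\infty$. For small complex $\varphi$ these five quantities are holomorphic and change by factors $1+O(\|\varphi\|_\infty)$, as the Neumann series shows.

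\subsection{The landscape}
Call $x$ \emph{good} if $|H-NE\,R(\cdot,x)^p|\le\chi N$ on $\widehat D_x$, and \emph{bad} otherwise. Let
\[
S_*(\lambda)=2^Ne^{-NE^2/2-\delta^{1/3}N},\qquad \bar S=S+S_* .
\]
By \eqref{e:range}, $S_*\ge e^{cN}\max(1,2^N\lambda)$. The letter $\cR$ denotes a remainder of the form $e^{C\delta N}\big(1+\sum_{x\text{ bad}}(k_x+q_x)\big)$.

\begin{lemma}\label{l:land}
\textup{(i)} For any constant $C_0$ there is an event $\Omega_0$ with $\PP(\Omega_0^c)\le e^{-C_0N}$ on which $\|H\|_\infty\le CN$ and every $x$ lies in a set $\Lambda$ with $\kappa|\Lambda|+\sum_{e\in\partial\Lambda}c_e\le e^{\delta N}$. On $\Omega_0$,
\begin{equation}\label{e:kq}
g_x\ge e^{-\delta N},\qquad k_x,\,q_x\le e^{\delta N}\min(\lambda w(x),1)\le e^{\delta N}(\lambda w(x))^{\alpha_0}.
\end{equation}

\textup{(ii)} $\EE[\cR/S_*;\Omega_0]\to0$.

\textup{(iii)} $\PP[\Psi<e^{\delta N}S_*]\le e^{-\delta N}$, and $\PP[\Psi\le2^Ne^{-cN}]\to1$.
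\end{lemma}

All integrands below are at most $e^{C(N+\|H\|_\infty)}$. We fix $C_0$ so large that, by the Cauchy--Schwarz inequality, $\Omega_0^c$ contributes $o(1)$ to their expectations.

\begin{proof}
(i) Let $u=\delta/(3\beta)$. Choose $d>0$ so that a ball of radius $dN$ has at most $\exp(N\min(\delta/3,u^2/8))$ points. Consider the spheres of radii $\lfloor idN/n\rfloor$, $1\le i\le n$, around $x$, and take one point on each. For $p$ large, the sum of their energies has variance at most $2nN$. So all of them exceed $uN$ with probability at most $e^{-nu^2N/4}$. There are at most $2^Ne^{nu^2N/8}$ choices of $x$ and of the points. If $n$ is large, then with the required probability every $x$ is surrounded by a sphere on which $H\le uN$. Let $\Lambda$ be its interior. The test function $\one_\Lambda$ gives $1/g_x\le e^{\delta N}$. Finally, $k_x\le1/g_x$ and $g_xq_x\le V(x)\le1$.

(ii) We have
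\begin{equation}\label{e:mom}
\EE(\lambda w(x))^{\alpha_0}=e^{-NE^2/2},\qquad \EE(\lambda^2w(x)w(z))^{\alpha_0}=e^{-NE^2(1-R(x,z)^p)} .
\end{equation}
Under the measure tilted by $w(x)^{\alpha_0}$, each $H(\sigma)-NER(\sigma,x)^p$ is centered normal with variance $N$. So $x$ is bad with tilted probability at most $2e^{\delta N-\chi^2N/2}$. Now use \eqref{e:kq}.

(iii) Let $W=\sum\min(\lambda w,1)$. Dropping $\cE$ from \eqref{e:Psi} and using $m\ge\min(w,1)/2$ gives $\Psi\ge\kappa W/4$. The Gaussian tail gives $\EE W\ge2^Ne^{-NE^2/2-o(N)}$. By \eqref{e:mom},
\[
\EE W^2\le e^{\delta N}\EE W+4^Ne^{-NE^2(1-\delta)}\le e^{C\delta N}(\EE W)^2 .
\]
Hence $\PP[W\ge\EE W/2]\ge e^{-C\delta N}$. Since $\log W$ is $\beta\sqrt N$-Lipschitz in $J$, Gaussian concentration gives $W\ge e^{-C\sqrt\delta N}\EE W$ with probability at least $1-e^{-\delta N}$. The upper bound on $\Psi$ follows from \eqref{e:kq} and \eqref{e:mom}.
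\end{proof}

\subsection{A trap acts as a single vertex}
For an arbitrary real function $H$ on $\Sigma$, call $x$ \emph{regular} if $|H-NER(\cdot,x)^p|\le\sqrt\chi N$ on $\widehat D_x$ and $\min_zg_z\ge e^{-\sqrt\chi N}$. On $\Omega_0$ a good point is regular, and it remains so if $H$ is changed by at most $C\chi N$. We write $\approx$ for equality up to an additive error $e^{-c\eta N}$.

\begin{lemma}\label{l:trap}
Let $x$ be regular. For a real function $h$ put $[h]=\max_{D_x^c}|h|+e^{-c\eta N}\|h\|_\infty$.
\begin{enumerate}
\item[(a)] If $|F|\le e^{C\sqrt\chi N}$ on $\Sigma$ and $|LF|\le e^{C\sqrt\chi N}$ on $\widehat D_x$, then $F\approx F(x)$ on $D_x^+$, and
\[
\sum_{e\text{ meets }D_x}c_e(\nabla_eF)^2+\kappa\sum_{D_x}m(1-m)F^2\approx0 .
\]
\item[(b)] If $w(z)\ge1$, then $|\partial_h\log g_z|\le[h]$. If also $z\notin\widehat D_x$, then $|\partial_h\log k_z|\le3[h]$. Moreover $|\partial_h\log\bar S|\le4[h]$. If $h$ vanishes off $D_x$, then $|\partial_hv_x|\le[h]$.
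\item[(c)] $g_x\sum_{z\in\widehat D_x}k_z\le2$.
\item[(d)] We have $(1-v_x)g_x\le g_x^\circ\le g_x$, and
\[
f(x)(1+\lambda Z_xg_x^\circ)\approx1-v_x,\qquad \sum_{z\in D_x}G_\lambda(x,z)\lambda w(z)\approx\frac{\lambda Z_xg_x^\circ}{1+\lambda Z_xg_x^\circ}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Edges leaving $\widehat D_x$ have conductance at most $e^{C\sqrt\chi N}$. Summing $LF$ over the sets $\widehat D_x\cap\{F\ge u\}$ shows that $c_e|\nabla_eF|\le e^{C\sqrt\chi N}$ for every edge inside $\widehat D_x$. Edges meeting $D_x^+$ have $c_e\ge e^{\gamma\eta N/4}$, and edges meeting $D_x\setminus D_x^+$ have $c_e\le e^{-\gamma\eta N/4}$. Also $m(1-m)\le e^{-\gamma\eta N/4}$ on $D_x$. Both claims follow.

(b) Part (a) applies to $G(z,\cdot)$, $G^\circ(x,\cdot)$ and $1-f^\circ$. By \eqref{e:ae}, $-\partial_hg_z$ is the energy of $G(z,\cdot)$ weighted by $\partial_h\log c_e$. The total energy is $g_z$, and links meeting $D_x$ contribute negligibly. This bounds $\partial_h\log g_z$, and hence $\partial_h\log k_z$. The remaining points $z$ have total weight $\sum k_z\le2^N\lambda+e^{C\sqrt\chi N}\le e^{-cN}S_*$, which gives the bound for $\bar S$. Finally, $\partial_hv_x$ is the same weighted bilinear form evaluated on $G^\circ(x,\cdot)$ and $1-f^\circ$.

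(c) Points with $R(z,x)^p<1/2$ have $k_z\le e^{-cN}$. For the other points, $Z_z\ge(1-o(1))Z_x$ and $g_z\ge G(x,z)\approx g_x$. Hence $g_xk_z\le(1+o(1))w(z)/Z_x$.

(d) The resolvent identity gives
\[
g_x-g_x^\circ=\sum_{z\notin D_x}G^\circ(x,z)\lambda w(z)G(z,x)\le v_xg_x .
\]
It also gives $f^\circ=f+G^\circ(\lambda w\one_{D_x}f)$ and $G^\circ=G_\lambda+G^\circ\lambda w\one_{D_x}G_\lambda$. Evaluate these at $x$. By (a), the functions $f$, $G^\circ(x,\cdot)$ and $G_\lambda(x,\cdot)$ are nearly constant on $D_x^+$, and $D_x\setminus D_x^+$ has negligible weight.
\end{proof}

Since $U_x\le e^{C\sqrt\chi N}$, part (d) shows that for regular $x$
\begin{equation}\label{e:qk}
(1-v_x-o(1))\,k_x\le q_x\le(1+o(1))\,k_x .
\end{equation}
In particular $\Psi\le(1+o(1))S+\cR$ on $\Omega_0$. By Lemma~\ref{l:land}, $S/\bar S\to1$ in probability.

\section{Comparison of the real system with independent traps}\label{s:comp}

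The following proposition is the central step.

\begin{proposition}\label{p:main}
Let $\gamma_N$ be admissible. Then, in probability,
\begin{equation}\label{e:indep}
S^{-1}\sum_xk_xv_x\to0\qquad\text{and}\qquad S^{-1}\sum_x|q_x-k_x|\to0 .
\end{equation}
Every subsequence has a further subsequence along which $\gamma_N$ converges and
\[
\EE\big[\Psi(\theta\lambda)/\Psi(\lambda)\big]\to\int\theta^\alpha\,\pi(d\alpha)\qquad\text{for all }\theta>0,
\]
where $\pi$ is a probability measure on $[\alpha_0-C\eta,\alpha_0+C\eta]$.
\end{proposition}

\subsection{The interaction between traps is bounded}
Let $T(\lambda)=\langle k,Gk\rangle$ and $\Theta(\lambda)=\EE[T/\bar S]$.

\begin{lemma}\label{l:T}
For every admissible sequence, $\limsup\Theta(\lambda)\le C_\eta$.
\end{lemma}

\begin{proof}
The idea is that, as $\lambda$ increases, the number of pairs of relevant traps grows faster than the number of relevant traps. A large value of $\Theta$ would therefore grow beyond its a priori bound.

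We work on $\Omega_0$ and put $u=Gk$. By \eqref{e:kq}, $k\le2e^{\delta N}m$. So $u\le e^{2\delta N}$ by \eqref{e:basic}, and $\Theta\le2e^{2\delta N}$ for all $\gamma\in I'$. Let $\partial_x=\partial_h$ with $h=R(\cdot,x)^p$. Gaussian integration by parts reads
\begin{equation}\label{e:ibp}
\EE[\partial_xF]=\EE[F\,H(x)/(\beta N)] .
\end{equation}
Let $x$ be good. Then $H(x)/(\beta N)=\alpha_0+O(\chi)$, and all but an exponentially small fraction of $Z_x$ comes from points with $R(\cdot,x)^p\ge1-4\chi/E$. Lemma~\ref{l:trap} therefore gives
\[
\partial_x\log k_x=y_x+O(\eta),\qquad \partial_x\log\bar S=O(\eta),\qquad |\partial_xT|\le C\eta T+\cR .
\]
For the last bound we wrote $\partial_xT=2\langle\partial_xk,u\rangle+\langle k,(\partial_xG)k\rangle$ and applied part (a) to $u$.

Apply \eqref{e:ibp} to $F=k_xT/\bar S^2$ and sum over $x$. Bad points contribute $o(1)$. Since $\lambda\partial_\lambda k_x=y_xk_x$ and $\lambda\partial_\lambda S_*=\alpha_0S_*$, we obtain
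\begin{equation}\label{e:T1}
\EE\big[T\bar S^{-2}\,\lambda\partial_\lambda\bar S\big]\le(\alpha_0+C\eta)\Theta+o(1).
\end{equation}

Next take $F=k_xu(x)/\bar S$. Here $\partial_xu=G\partial_xk+(\partial_xG)k$. By Lemma~\ref{l:trap}(c), the pairs $(x,z)$ with $z\in\widehat D_x$ contribute at most $2S+\cR$ to $T$. Together with part (b) this gives
\[
\Big|\sum_xk_x(G\partial_xk)(x)\Big|\le C\eta T+CS+\cR .
\]
For the other term, write $R(\sigma,x)^p=\hat\sigma\cdot\hat x$ with the unit vectors $\hat\sigma=N^{-p/2}\sigma^{\otimes p}$. By \eqref{e:ae}, $\partial_x\log c_e=\xi_e\cdot\hat x$ with $|\xi_e|\le1$. Summing over edges and links to the source, with functions extended by $0$ at the source, we find
\begin{align*}
\Big|\sum_xk_x((\partial_xG)k)(x)\Big|&=\Big|\sum_ec_e\,\nabla_eu\ \xi_e\cdot\nabla_e\sum_xG(\cdot,x)k_x\hat x\Big|\\
&\le T^{1/2}\Big(\sum_{x,z}k_xG(x,z)k_zR(x,z)^p\Big)^{1/2}\le T^{1/2}(\delta T+2S+\cR)^{1/2}.
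\end{align*}
This is at most $2\eta T+C_\eta S+\cR$. Since $\lambda\partial_\lambda T=2\sum y_xk_xu(x)$, \eqref{e:ibp} yields
\begin{equation}\label{e:T2}
\EE\big[\bar S^{-1}\lambda\partial_\lambda T\big]\ge(2\alpha_0-C\eta)\Theta-C_\eta .
\end{equation}
Subtracting \eqref{e:T1} gives $\lambda\Theta'\ge c(\Theta-C_\eta)$ for all $\gamma\in I'$. From an admissible value we can increase $\lambda$ by a factor $e^{cN}$ without leaving $I'$. If $\Theta\ge C_\eta+1$ initially, this contradicts $\Theta\le2e^{2\delta N}$.
\end{proof}

\subsection{The environment seen from a trap}
Let $x=(1,\dots,1)$ and define
\[
dQ=\omega\,d\PP,\qquad \omega=|\Sigma|\,k_x/\bar S .
\]
By symmetry, $Q$ describes the environment around a point $z$ chosen with weight $k_z/\bar S$. It is invariant under permutations of the coordinates, its mass tends to $1$, and $Q[\Omega_0,\ x\text{ good}]\to1$.

Let $\langle\cdot\rangle$ denote the Gibbs measure restricted to $D_x^+$, and put
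\[
r=\langle R(\sigma,x)^{p-1}\rangle,\qquad \tanh t_i=\langle\sigma_i\rangle,\qquad B_i=N^{-(p-1)/2}\sum_{i_2,\dots,i_p}J_{i\,i_2\dots i_p}.
\]
Under $\PP$ the $B_i$ are independent standard normal variables, and $\sum_iB_i=H(x)$. The next proposition says that the bottom of a trap is a pure state. It is proved in Section~\ref{s:bottom}.

\begin{proposition}\label{p:bottom}
With $Q$-probability tending to $1$, the set $\{\dist(\cdot,x)>p^{-5}N\}$ has exponentially small $\langle\cdot\rangle$-measure, and the covariance matrix of $\sigma$ under $\langle\cdot\rangle$ has norm at most $5$. Under $Q$, $t_1$ is tight and every exponential moment of $B_1$ is bounded.
\end{proposition}

For $z\in\Sigma$ let
\[
\varphi_z(\sigma)=\sigma_1z_1R(\sigma,z)^{p-1}\one\{\sigma\notin D_z\},\qquad\text{so that }\|\varphi_z\|_\infty\le\eta,
\]
and let $\DD=\{b\in\mathbb C:|b|<10\}$. There is no maximum principle for complex conductances. The following substitute is proved in Section~\ref{s:complex}.

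\begin{proposition}\label{p:complex}
On $\Omega_0$, $\ \sum_{z\text{ good}}k_z\sup_{b\in\DD}|f^{b\varphi_z}(z)|\le C(S+T+\Psi)$.
\end{proposition}

Write $y=y_x$, $O=1-v_x$, $t=t_1$, $B=B_1$, and
\[
\ee=\Big(r,\ \frac1N\sum_i\delta_{(t_i,B_i)}\Big),\qquad \zeta=(\ee,t,B),\qquad \zeta^b=(\ee,\ t+rb,\ B+b/\beta).
\]
The variable $\ee$ is the macroscopic type of the trap. Define the following holomorphic functions on $\DD$:
\begin{gather*}
\hat Z(b)=\frac{\cosh(t+rb)}{\cosh t},\qquad \hat g(b)=\frac{g_x^{b\varphi_x}}{g_x},\qquad \hat S(b)=\frac{\bar S^{b\varphi_x}}{\bar S},\\
\hat O(b)=y\,f^{b\varphi_x}(x)\big(1+\lambda Z_x(g_x^\circ)^{b\varphi_x}\big).
\end{gather*}
We have $|\hat g-1|+|\hat S-1|\le C\eta$ and $|\hat O(b)|\le2|f^{b\varphi_x}(x)|$. We redefine $\hat O=0$ unless $\Omega_0$ holds and $x$ is good. Then $E_Q\sup_\DD|\hat O|$ is bounded, by Proposition~\ref{p:complex} and Lemma~\ref{l:T}.

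For real $b\in\DD$ define $H_b$ by $\beta H_b=\beta H+b\sigma_1R(\sigma,x)^{p-1}$. This is the shift of the couplings that adds $b/\beta$ to $B_1$ and fixes all orthogonal directions. We claim that, up to errors tending to $0$ in $Q$-probability,
\begin{equation}\label{e:shift}
\begin{gathered}
\zeta(H_b)=\zeta^b,\qquad Z_x(H_b)/Z_x=\hat Z(b),\\
g_x(H_b)/g_x=\hat g(b),\qquad \bar S(H_b)/\bar S=\hat S(b),\qquad y\,O(H_b)=\hat O(b).
\end{gathered}
\end{equation}
Indeed, by Proposition~\ref{p:bottom}, $R(\sigma,x)$ has variance at most $5/N$ under $\langle\cdot\rangle$. So the shift tilts $\langle\cdot\rangle$ by $e^{br\sigma_1}$, up to $o(1)$ in total variation. This gives the new values of $Z_x$, $t$ and $r$. The tilt changes $\langle\sigma_i\rangle$ by $O(|\Cov(\sigma_1,\sigma_i)|)$, and the squares of these covariances sum to at most $25$. So $\ee$ changes by $o(1)$. For the second line, note that $\beta H_b$ and $\beta H+b\varphi_x$ differ only on $D_x$, and apply Lemma~\ref{l:trap}(b),(d).

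The Cameron--Martin formula and \eqref{e:shift} give, for uniformly bounded $\Phi$,
\begin{equation}\label{e:CM}
E_Q[\Phi(H)]=E_Q[\Phi(H_b)W_b]+o(1),\qquad W_b=\frac{\exp(b-bB/\beta-b^2/2\beta^2)}{\big(y+(1-y)\hat Z(b)\hat g(b)\big)\hat S(b)} .
\end{equation}

\subsection{The exact power law}
Pass to a subsequence along which $\gamma_N$ converges and $(\zeta,y,O,\hat g,\hat S,\hat O)$ converges in law under $Q$. We keep the same letters for the limit and write $\mathbf E$ for its expectation. By \eqref{e:CM},
\begin{equation}\label{e:CM2}
\mathbf E[\Phi(\zeta)]=\mathbf E[\Phi(\zeta^b)W_b]
\end{equation}
for bounded continuous $\Phi$, and hence for bounded measurable $\Phi$. The variables $\ee,y,O$ are invariant under permutations of the coordinates. So, given these variables, the law of $(t,B)$ is the empirical measure contained in $\ee$. This passes to the limit, and therefore
\begin{equation}\label{e:ci}
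(t,B)\text{ and }(y,O)\text{ are conditionally independent given }\ee .
\end{equation}
Let $\vartheta_\theta=\theta/(y+\theta(1-y))$. Before the limit, this equals $k_x(\theta\lambda)/k_x(\lambda)$.

\begin{lemma}\label{l:liouville}
There is a function $\alpha=\alpha(\ee)$ with $|\alpha-\alpha_0|\le C\eta$ such that, almost surely, for all $\theta>0$,
\[
\mathbf E[\vartheta_\theta\mid\ee]=\theta^\alpha,\qquad \mathbf E[\vartheta_\theta O\mid\ee]=\theta^\alpha\,\mathbf E[O\mid\ee].
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a functional equation.} Put
\[
M(\theta)=\mathbf E[\vartheta_\theta\mid\ee],\qquad M^O(\theta)=\mathbf E[O\,\theta\partial_\theta\vartheta_\theta\mid\ee]=\mathbf E\Big[\frac{\theta yO}{(y+\theta(1-y))^2}\Bigm|\ee\Big].
\]
Both are holomorphic on $\mathbb C\setminus(-\infty,0]$. The function $M$ has no zeros there, because $\arg\vartheta_\theta$ lies between $0$ and $\arg\theta$. For $\theta>0$ the functions
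\begin{align*}
\cK_\theta(b)&=\mathbf E\Big[\frac{\theta}{(y+\theta(1-y)\hat g(b))\,\hat S(b)}\Bigm|\zeta\Big],\\
\cK^O_\theta(b)&=\mathbf E\Big[\frac{\theta\,\hat O(b)}{(y+\theta(1-y)\hat g(b))^2\,\hat S(b)}\Bigm|\zeta\Big]
\end{align*}
are holomorphic on $\DD$, and $\cK_\theta(b)=M(\theta)(1+O(\eta))$ by \eqref{e:ci}.

Fix a real $b\in\DD$ and a bounded continuous function $\psi$. Let $\theta'$ be $\theta/\hat Z(b)$ evaluated at $\zeta^{-b}$. By \eqref{e:ci},
\[
\mathbf E[\psi(\zeta^{-b})M(\theta')]=\mathbf E[\psi(\zeta^{-b})\vartheta_{\theta'}] .
\]
Transform the left side by \eqref{e:CM2}, and the right side by \eqref{e:CM} and \eqref{e:shift}. The shift multiplies $U_x$ by $\hat Z\hat g$, and on the right side the factor $\hat Z$ cancels against the one in $\theta'$. The same computation applies with $O\theta\partial_\theta\vartheta_\theta$ in place of $\vartheta_\theta$. Since $\psi$ is arbitrary, we get
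\begin{equation}\label{e:fe}
n_b\,M\big(\theta/\hat Z(b)\big)=\cK_\theta(b),\qquad n_b\,M^O\big(\theta/\hat Z(b)\big)=\cK^O_\theta(b),
\end{equation}
where $n_b=\hat Z\,\mathbf E[(y+(1-y)\hat Z\hat g)^{-1}\hat S^{-1}\mid\zeta]>0$ does not depend on $\theta$. By continuity, \eqref{e:fe} holds almost surely for all $\theta>0$ and all real $b\in\DD$.

By \eqref{e:CM2}, the law of $\zeta$ is quasi-invariant under $\zeta\mapsto\zeta^b$. Also $r\in[1/2,1]$. Hence the conditional law of $t$ given $\ee$ charges $(-1,1)$. For almost every $\ee$ we may therefore fix $(t,B)$ with $|t|<1$ at which \eqref{e:fe} holds.

\emph{Step 2: removing the cut.} Let $\Gamma$ be holomorphic on $\mathbb C\setminus(-\infty,0]$. Suppose that, for every $\theta>0$, the function $b\mapsto\Gamma(\hat Z(b)/\theta)$ extends from the real axis to a holomorphic function $\Gamma_\theta$ on $\DD$. We claim that $\Gamma$ extends to an entire function with values in $\bigcup_\theta\Gamma_\theta(\DD)$.

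The variable $z=t+rb$ covers the disc $|z|<4$. By analytic continuation,
\[
\Gamma\Big(\frac{\cosh z}{\theta\cosh t}\Big)=\Gamma_\theta\Big(\frac{z-t}r\Big)\qquad\text{for }|z|<4,\ |\mathrm{Im}\,z|<\pi/2 .
\]
On the disc $|\xi|<1$, the function $z(\xi)=i(\pi/2-\arcsin\xi)$ is holomorphic and satisfies $\cosh z(\xi)=\xi$ and $|z(\xi)|\le\pi$. It maps $(0,1)$ into the region above. Substituting it on the right-hand side extends $\Gamma$ to the disc of radius $1/(\theta\cosh t)$ around $0$. Letting $\theta\to0$ proves the claim.

\emph{Step 3: the power law.} Fix $\theta_0>0$ and take $\Gamma(\xi)=M(\theta_0/\xi)/M(1/\xi)$. By \eqref{e:fe}, $\Gamma_\theta=\cK_{\theta_0\theta}/\cK_\theta$, which is bounded by $2\max(1,\theta_0)$. By Step 2 and Liouville's theorem, $\Gamma$ is constant. Since $M(1)=1$, $M$ is multiplicative. So $M(\theta)=\theta^\alpha$ with $\alpha=M'(1)=\mathbf E[y\mid\ee]$.

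To locate $\alpha$, differentiate the identity $\mathbf E[W_b\mid\ee]=1$ at $b=0$:
\[
\mathbf E\big[1-B/\beta-(1-y)\,r\tanh t\bigm|\ee\big]=O(\eta).
\]
Since $\sum_iB_i=H(x)$ and $x$ is good, $\mathbf E[B\mid\ee]=E+O(\chi)$. By Proposition~\ref{p:bottom}, $\mathbf E[1-r\tanh t\mid\ee]\le\eta$. Hence $\alpha=\alpha_0+O(\eta)$. In particular $M(0+)=0$, so $y>0$ almost surely.

\emph{Step 4: independence.} Now take $\Gamma(\xi)=M^O(1/\xi)/M(1/\xi)$, for which $\Gamma_\theta=\cK^O_\theta/\cK_\theta$. By Step 2, $\Gamma$ is entire. The inequality
\[
|y+\theta(1-y)|\ge\cos(\tfrac12\arg\theta)\,(y+|\theta|(1-y))
\]
and Step 3 give $|\Gamma(\xi)|\le\cos^{-2}(\frac12\arg\xi)$. So the means of $\log^+|\Gamma|$ over circles centered at $0$ are uniformly bounded. By subharmonicity $\Gamma$ is bounded, hence constant. Thus $M^O(\theta)$ is a multiple of $\theta^\alpha$. Integrating against $d\theta/\theta$ from $0$ shows that the same is true of $\mathbf E[\vartheta_\theta O\mid\ee]$. Its value at $\theta=1$ determines the constant.
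\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:main}]
Let $\pi$ be the law of $\alpha$. It is supported in $[\alpha_-,\alpha_+]$, where $\alpha_\pm=\alpha_0\pm C\eta$. By Lemma~\ref{l:liouville},
\begin{equation}\label{e:Sratio}
\EE[S(\theta\lambda)/\bar S(\lambda)]=E_Q[\vartheta_\theta]\to\int\theta^\alpha\pi(d\alpha).
\end{equation}
Let $\theta>1$. Since $v\le V=Gq$, the Cauchy--Schwarz inequality and \eqref{e:basic} give
\[
\sum_zk_z(\theta\lambda)\,v_z(\lambda)\le T(\theta\lambda)^{1/2}\Psi(\lambda)^{1/2}.
\]
The left side is also at most $\theta S(\lambda)$, and $\Psi\le2\bar S$ with probability tending to $1$. Divide by $\bar S(\lambda)$ and take expectations. By Lemmas~\ref{l:liouville} and~\ref{l:T} and by \eqref{e:Sratio},
\[
\theta^{\alpha_-}\mathbf E[1-O]\le\mathbf E[\vartheta_\theta(1-O)]\le\limsup\Big(2\,\Theta(\theta\lambda)\,\EE\frac{\bar S(\theta\lambda)}{\bar S(\lambda)}\Big)^{1/2}\le C_\eta\,\theta^{\alpha_+/2}.
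\]
Since $\alpha_->\alpha_+/2$, letting $\theta\to\infty$ gives $O=1$ almost surely. This holds for every subsequential limit, which proves the first part of \eqref{e:indep}. The second part follows from \eqref{e:qk} and Lemma~\ref{l:land}(ii). In particular $\Psi/S\to1$ in probability, both at $\lambda$ and at $\theta\lambda$. All the ratios involved are bounded, so \eqref{e:Sratio} gives the last assertion.
\end{proof}

\section{Properties of the bottom of a trap}\label{s:bottom}

In this section we prove Proposition~\ref{p:bottom}. We use the following result of Anari, Jain, Koehler, Pham and Vuong. Hessians refer to the multilinear extension.

\begin{theorem}[\cite{AJKPV}]\label{t:AJKPV}
There are absolute constants $A_1,A_2>0$ with the following property. Let $\mu\propto e^{F}$ on $\{-1,1\}^n$, and suppose $b:=\max_\sigma\|\nabla^2F(\sigma)\|_{\rm op}\le A_1$. Then the discrete-time Glauber dynamics of $\mu$ has spectral gap at least $1/((1+A_2b)n)$.
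\end{theorem}

Testing on linear functions shows that the covariance matrix of $\mu$ then has norm at most $1+A_2b$.

We also need a way to transfer Gaussian tail bounds to $Q$. Let $\xi$ be a linear function of the couplings, let $h=\Cov(\beta H(\cdot),\xi)$, and let $u>0$. Suppose that for every $H$ in an event $\Omega$ we have $\partial_h\log\omega\le\Lambda$ on the segment from $\beta H-uh$ to $\beta H$. Since $\EE\omega\le1$, the Cameron--Martin formula gives
\begin{equation}\label{e:tilt}
E_Q[e^{u\xi};\Omega]\le\exp\big(u\Lambda+\tfrac12u^2\Var\xi\big).
\end{equation}
We may always take $\Lambda=6\|h\|_\infty$, with no restriction on $H$. For $\xi=\pm B_1$ this bounds the exponential moments of $B_1$.

\emph{Step 1: few spins are flipped.} Let $\Omega=\Omega_0\cap\{x\text{ good}\}$. Let $\sigma\in D_x^+$ be at distance $dN\ge p^{-5}N$ from $x$, and put $s=1-R(\sigma,x)^p$. On $\Omega$, the points with $s>4\chi/E$ have total weight at most $e^{\delta N-2\beta\chi N}w(x)$. So assume $s\le4\chi/E$. Then $pd\le s\le2pd$.

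Take $\xi=H(\sigma)-(1-s)H(x)$. Then $\Var\xi\le2sN$ and
\[
h(z)=\beta N\big[R(z,\sigma)^p-R(z,x)^pR(x,\sigma)^p\big],\qquad h(x)=0 .
\]
Since $|R(z,\sigma)-R(z,x)R(x,\sigma)|\le4d$, we have $|h|\le CsN$ everywhere and $|h|\le C\eta sN$ off $D_x$. A point $z\in D_x^+$ is at distance $d_zN\le CKN/p$ from $x$, and $R(z,\sigma)\ge R(z,x)R(x,\sigma)-4dd_z$. So $h\ge-\eta sN$ on $D_x^+$.

With $u=E/8$, the point $x$ is regular along the whole segment. By Lemma~\ref{l:trap}(b),
\[
\partial_h\log\omega=-(1-y)(\partial_h\log Z_x+\partial_h\log g_x)-\partial_h\log\bar S\le C\eta sN .
\]
Now \eqref{e:tilt} gives $Q[\Omega,\ \xi\ge EsN/2]\le e^{-E^2sN/32}$. If instead $\xi<EsN/2$, then $H(\sigma)-H(x)\le-EsN/4$ on $\Omega$. There are at most $e^{6dN\log p}$ points at distance $dN$, and $s\ge pd$. Summing the probabilities and the weights over $\sigma$ proves the first assertion.

\emph{Step 2: few spins interact weakly.} Let $\mathcal I$ be a set of at most $2p^{-5}N$ coordinates. Let $z$ agree with $x$ off $\mathcal I$, and let $\mathbf v$ be a unit vector supported on $\mathcal I$. Take $\xi=\mathbf v\cdot\nabla^2H(z)\mathbf v$. The Fourier--Walsh coefficients of $H$ are independent and have degree at most $p$. The variances of those containing two given distinct indices sum to at most $p^2/N$. Hence
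\[
\Var\xi\le p^4/N,\qquad \|h\|_\infty\le\beta p^2\|\mathbf v\|_1^2/N\le Cp^{-3}.
\]
By \eqref{e:tilt}, $Q[|\xi|\ge2p^{-1/4}]\le2\exp(-p^{-9/2}N/2)$. There are at most $\exp(CNp^{-5}\log p)$ choices of $\mathcal I$, of $z$, and of $\mathbf v$ in a $1/4$-net. So, with $Q$-probability tending to $1$, all these restricted Hessians have norm at most $4p^{-1/4}$.

\emph{Step 3: covariances.} We use duplicate variables, as in \cite{Gin70}. Let $\sigma,\sigma'$ be independent samples from $\langle\cdot\rangle$, and put $\bar\sigma=(\sigma+\sigma')/2$ and $\tau=(\sigma-\sigma')/2$. By Step 1, except with exponentially small probability, $\bar\sigma$ differs from $x$ in at most $2p^{-5}N$ coordinates. Given such a $\bar\sigma$, the vector $\tau$ ranges over all signs on $\{i:\bar\sigma_i=0\}$, with weight
\[
\exp\big(\beta H(\bar\sigma+\tau)+\beta H(\bar\sigma-\tau)\big).
\]
This law is symmetric. By Step 2 and Theorem~\ref{t:AJKPV}, its covariance matrix has norm at most $2$. So for every unit vector $\mathbf v$, $\Var(\mathbf v\cdot\sigma)=2\langle(\mathbf v\cdot\tau)^2\rangle\le4+o(1)$.

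\emph{Step 4: tightness of $t_1$.} Let $\sigma^i$ be $\sigma$ with the $i$-th spin flipped. The Gaussian vector $(H(\sigma)-H(\sigma^i))_i$ has covariance matrix of norm at most $C_p$. By a union bound, with $\PP$-probability tending to $1$,
\begin{equation}\label{e:lip}
\sum_i\big(H(\sigma)-H(\sigma^i)\big)^2\le C_pN\qquad\text{for all }\sigma .
\end{equation}
This event is invariant under sign changes, so its $Q$-probability also tends to $1$. By permutation invariance, $\langle(H(\sigma)-H(\sigma^1))^2\rangle$ is tight under $Q$. Flipping the first spin and using Step 1 shows that $1/\langle\one\{\sigma_1=\pm1\}\rangle$ is tight for both signs. Hence $t_1$ is tight. \qed

\section{Complex perturbations of the network}\label{s:complex}

We now prove Proposition~\ref{p:complex}; here $x$ again denotes a general point. If all traps saw the same perturbation, an energy estimate would suffice. We therefore write $\varphi_x$ in terms of perturbations that depend on $x$ through only a few bits.

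On good points, the relation $z\in\widehat D_x$ forces $R(x,z)^p\ge1/2$, so it is an equivalence relation. Choose one point from each class, independently and with probabilities proportional to $k$. Let $\cX$ be the set of chosen points, and for $x\in\cX$ let $\tilde k_x$ be the total $k$-weight of its class. The sets $D_x$, $x\in\cX$, are disjoint. By Lemma~\ref{l:trap}(c), the mean of $\langle\tilde k,G\tilde k\rangle$ is at most $T+2S$. It is therefore enough to show that, for each choice of $\cX$,
\begin{equation}\label{e:goal}
\sum_{x\in\cX}\tilde k_x\sup_{b\in\DD}|V^{b\varphi_x}(x)|\le C\cA,\qquad \cA:=S+\langle\tilde k,G\tilde k\rangle+\Psi .
\end{equation}

\emph{Step 1: the energy estimate.} Let $\varphi$ be complex with $\|\varphi\|_\infty\le1$. Each conductance is multiplied by a factor with argument in $[-1,1]$ and modulus in $[c,C]$. So the perturbed form is bounded and coercive relative to the original one, and $V^\varphi$ is holomorphic in $\varphi$. We have
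\[
(L^\varphi+\kappa m^\varphi+\lambda w^\varphi)(V^\varphi-V)=\lambda w^\varphi f-(L^\varphi+\kappa m^\varphi)V .
\]
Testing against the conjugate of $V^\varphi-V$ gives $\cE(|V^\varphi|)+\kappa\sum m|V^\varphi|^2\le C\Psi$. Hence, for all weights $k'\ge0$,
\begin{equation}\label{e:energy}
\sum_xk'_x|V^\varphi(x)|\le C\langle k',Gk'\rangle^{1/2}\Psi^{1/2}.
\end{equation}

\emph{Step 2: perturbations with few values.} Expand $V^\varphi(x)=\sum_nV_x^{(n)}(\varphi,\dots,\varphi)$ in symmetric multilinear forms. A \emph{kernel} is a family $\psi=(\psi_x)_{x\in\cX}$ of complex functions on $\Sigma$. Suppose that the kernels $\psi^1,\dots,\psi^n$ are bounded by $1$, and that $x\mapsto(\psi^1_x,\dots,\psi^n_x)$ takes at most $2^M$ values, where $M\ge n\ge1$. We claim that
\begin{equation}\label{e:bits}
\sum_x\tilde k_x\big|V_x^{(n)}(\psi_x^1,\dots,\psi_x^n)\big|\le C\cA\,(CM/n)^n .
\end{equation}
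Splitting into real and imaginary parts and polarizing costs a factor $(2e)^n$. So we may assume that all the kernels equal one real kernel $\psi$.

The function $z\mapsto\sum_x\tilde k_x|V^{z\psi_x}(x)|$ is log-subharmonic. On $[-1,1]$ it is at most $\cA$, because $0\le V\le1$ in a real network. On the unit disc it is at most $C2^{M/2}\cA$. To see this, apply \eqref{e:energy} on each level set of $x\mapsto\psi_x$, and sum using the Cauchy--Schwarz inequality and $G\ge0$. In a half-disc, the harmonic measure of the arc seen from $z$ is at most $2|z|$. So the function is at most $C\cA2^{M|z|}$. Cauchy's formula on the circle $|z|=n/M$ gives \eqref{e:bits}.

\emph{Step 3: averages of such perturbations.} Fix $s\in(0,1]$. Consider representations $\psi=\mathsf E[\Xi\tilde\psi]$, where $(\Xi,M,\tilde\psi)$ is random, $\Xi\in\mathbb C$, and the kernel $\tilde\psi$ is bounded by $1$ and takes at most $2^M$ values as a function of $x$. Let $\|\psi\|_s$ be the infimum of $\mathsf E[|\Xi|e^{sM}]$ over all representations. This is a norm, and it is submultiplicative for pointwise products.

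Use independent representations in the $n$ arguments of $V^{(n)}_x$. Apply \eqref{e:bits} with $M=n+\sum_iM_i$, and note that $(M/n)^n\le s^{-n}e^{sM}$. This gives
\begin{equation}\label{e:norm}
\sum_x\tilde k_x\big|V_x^{(n)}(\psi_x,\dots,\psi_x)\big|\le C\cA\,\big(C\|\psi\|_s/s\big)^n .
\end{equation}

Three kernels can be represented with a single bit. First, $\Upsilon_x(\sigma)$ is the mean of $\prod\sigma_ix_i$ over $2\ell$ independent uniform indices, and this product depends on $x$ through one sign. The same holds for $\sigma_1x_1R(\sigma,x)^j$. (When $p$ is even, all these products are even in $\sigma$.) Finally, with independent random signs $\epsilon_z$,
\[
\one_{D_x}=\mathsf E\Big[\epsilon_x\sum_{z\in\cX}\epsilon_z\one_{D_z}\Big].
\]
So these three kernels have norm at most $e$. Also $\|1\pm i\sqrt s\,\Upsilon\|_s\le e^s\sqrt{1+s}\le1+3s$. For real $u$, put $\Lambda=|u|/\sqrt s$ and expand
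\[
e^{iu\Upsilon}=e^{-\Lambda}\sum_{n\ge0}\frac{\Lambda^n}{n!}\big(1+i\,\mathrm{sgn}(u)\sqrt s\,\Upsilon\big)^n ,
\]
which is the Poisson estimator of \cite{BPRF06}. It gives
\begin{equation}\label{e:poisson}
\|e^{iu\Upsilon}\|_s\le e^{3|u|\sqrt s}.
\end{equation}

\emph{Step 4: interpolation.} The kernel $\Upsilon^K$ is small only off $D_x$, so \eqref{e:norm} cannot be applied to it directly. For $z\in\mathbb C$ put
\[
F_z(\xi)=\xi^Ke^{z(1/4-\xi^2)},\qquad \psi^z_x(\sigma)=\sigma_1x_1R(\sigma,x)^j\,F_z(\Upsilon_x(\sigma))\,(1-\one_{D_x}(\sigma)).
\]
Then $\psi_x^0=\varphi_x$. Let $\re z=2K$. The inequality $u^K\le\eta e^{K(2u-1)}$ for $u\ge0$ gives, for real $\xi$,
\[
\big|F_z(\xi\pm i/|z|)\big|\le\eta\exp\big(-2K(|\xi|-\tfrac12)^2+2|\xi|+2\big).
\]
So the Fourier transform of $F_z$ at $u$ is at most $C\eta e^{-|u|/|z|}$ in modulus. With $s=1/(36|z|^2)$, Fourier inversion and \eqref{e:poisson} give $\|\psi^z\|_s\le C\eta|z|$.

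Consider now the function
\[
z\longmapsto|4K-z|^{-3n}\sum_x\tilde k_x\big|V_x^{(n)}(\psi^z_x,\dots,\psi^z_x)\big| .
\]
On the line $\re z=2K$ we have $|4K-z|=|z|$, so the function is at most $C\cA(C\eta)^n$ there, by \eqref{e:norm}. It is subharmonic in the half-plane $\re z\le2K$. It also tends to $0$ at infinity in that half-plane: $0\le\Upsilon_x<1/2$ off $D_x$, so $|\psi^z|\le e^{K/2}$. The maximum principle at $z=0$ yields
\[
\sum_x\tilde k_x\big|V_x^{(n)}(\varphi_x,\dots,\varphi_x)\big|\le C\cA\,(CK^32^{-K})^n .
\]
For $K$ large the last bracket is less than $1/20$. Multiplying by $10^n$ and summing over $n$ gives \eqref{e:goal}. \qed

\section{Convergence of the clock process and aging}\label{s:final}

\subsection{Self-averaging and the choice of time scales}

\begin{lemma}\label{l:var}
$\Var\log\Psi(\lambda)=O(1/N)$.
\end{lemma}

\begin{proof}
Let $\mu_e=c_e(\nabla_ef)^2/\Psi$, for links of all three kinds, and let $\mu(\sigma)=\sum_e\mu_ea_e(\sigma)$. Then $\mu$ has mass at most $1$, and $\partial_\varphi\log\Psi=\mu(\varphi)$. Differentiating once more,
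\[
\partial^2_\varphi\log\Psi=\sum_e\mu_e\frac{\partial_\varphi^2c_e}{c_e}-\mu(\varphi)^2-\frac2\Psi\big\|\Pi\big((\partial_\varphi\log c)\nabla f\big)\big\|^2_{\ell^2(c)} .
\]
Here $\Pi$ is the orthogonal projection onto gradients of functions vanishing at the source and the ground. Each term is at most $C\mu(\varphi^2)$ in absolute value. So the Hessian of $\log\Psi$ is given by an operator $\mathsf B$ on $L^2(\mu)$ with $\|\mathsf B\|\le C$.

Let $\varpi_n=\mu^{\otimes2}(R^n)$. This is the average of $\mu(\sigma_{\mathbf i})^2$ over $\mathbf i\in\{1,\dots,N\}^n$, where $\sigma_{\mathbf i}=\sigma_{i_1}\cdots\sigma_{i_n}$. Let $n\in\{2,4\}$, and suppose that $i_1$ occurs only once in $\mathbf i$. By the sign symmetry of that spin, $\mu(\sigma_{\mathbf i})$ has mean zero given the couplings not involving $i_1$. The Gaussian Poincar\'e inequality in the other couplings gives
\[
\EE\,\mu(\sigma_{\mathbf i})^2\le\beta^2p\,N^{1-p}\sum_{\mathbf j\in\{1,\dots,N\}^{p-1}}\EE\,\langle\sigma_{\mathbf i},\mathsf B\,\sigma_{i_1}\sigma_{\mathbf j}\rangle_{L^2(\mu)}^2 .
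\]
Let $\mathsf K_l$ be the operator on $L^2(\mu)$ with kernel $R^l$; for even $p$ we fix a representative of each pair $\pm\sigma$. Its Hilbert--Schmidt norm is $\varpi_{2l}^{1/2}$. Put $\mathsf B'=\sigma_{i_1}\mathsf B\sigma_{i_1}$. The average of the squared scalar product over $\mathbf j$ and $i_2,\dots,i_n$ equals $\mathrm{Tr}(\mathsf K_{n-1}\mathsf B'\mathsf K_{p-1}\mathsf B')$. Adding the terms in which $i_1$ is repeated, we get
\begin{equation}\label{e:varpi}
\EE\varpi_n\le Cp\,\EE(\varpi_{2n-2}\varpi_{2p-2})^{1/2}+3N^{-1}\EE\varpi_{n-2}.
\end{equation}

On $\Omega_0$, compare $f$ in \eqref{e:Psi} with $f\one_{\Lambda^c}$, where $\Lambda$ is as in Lemma~\ref{l:land}(i). This shows that $\mu(\sigma)\le e^{\delta N}/\Psi$ for every $\sigma$. By Lemma~\ref{l:land}(iii), $\EE\mu^{\otimes2}(|R|>1-\delta)$ is therefore exponentially small. Up to this error, $\varpi_{2p-2}\le(1-\delta)^{2p-6}\varpi_n$. Also $\varpi_{2n-2}\le\varpi_n$. Since $p$ is large, the first term on the right of \eqref{e:varpi} is at most $\frac12\EE\varpi_n$ plus an exponentially small quantity. Hence $\EE\varpi_2=O(N^{-1})$ and $\EE\varpi_4=O(N^{-2})$. The Poincar\'e inequality in all couplings now gives $\Var\log\Psi\le\beta^2N\,\EE\varpi_p\le\beta^2N\,\EE\varpi_4$.
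\end{proof}

Along the subsequences of Proposition~\ref{p:main} we therefore have, in probability,
\begin{equation}\label{e:Phi}
\Psi(\theta\lambda)/\Psi(\lambda)\to\Phi(\theta):=\int\theta^\alpha\pi(d\alpha).
\end{equation}
Define
\[
\alpha_N(\gamma)=\EE\log\frac{\Psi(e\lambda)}{\Psi(\lambda)},\qquad r_N(\gamma)=|\Sigma|\,e^{-\EE\log\Psi(\lambda)},\qquad \Delta_N(\gamma)=\alpha_N(\gamma)-\alpha_N(\gamma+\tfrac1N).
\]
Along such a subsequence $\alpha_N(\gamma_N)\to\log\Phi(e)$, which proves Theorem~\ref{t:clock}(i). Moreover,
\[
\Delta_N(\gamma_N)\to\log\big(\Phi(e)\Phi(1/e)\big)\ge0
\]
by the Cauchy--Schwarz inequality, with equality only if $\pi$ is a point mass. The sequence $\gamma_N$ was arbitrary, so $\liminf_N\inf_I\Delta_N\ge0$.

On the other hand, $\Psi$ is increasing and concave, so $0\le\alpha_N\le1$. By telescoping, $|\int_I\Delta_N\,d\gamma|\le1/N$. It follows that $\epsilon_N:=\int_I|\Delta_N|\,d\gamma\to0$. We set
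\[
I_N=\{\gamma\in I:\ |\Delta_N(\gamma)|\le\sqrt{\epsilon_N}\}.
\]
Then $\mathrm{Leb}(I\setminus I_N)\to0$. For $\gamma_N\in I_N$, every limit in \eqref{e:Phi} is $\Phi(\theta)=\theta^\alpha$ with $\alpha=\lim\alpha_N(\gamma_N)$.

To prove both theorems, it now suffices to prove the Remark following Theorem~\ref{t:aging} along a subsequence satisfying \eqref{e:Phi}.

\subsection{Mixing of the fast chain}
We use the method of paths \cite{DS91}, which was applied to the REM in \cite{FIKP98,CW17}.

\begin{lemma}\label{l:gap}
With probability tending to $1$, the spectral gap of $Y$ is at least $e^{-CN^{2/3}}$.
\end{lemma}

\begin{proof}
It suffices to work on the full cube. The part of $H$ of Fourier--Walsh degree less than $p$ has variance at most $p^2$ at each point. So we may assume that it is $O(\sqrt N)$ uniformly, and that \eqref{e:lip} holds.

Starting from $z$, resample the spins uniformly, one at a time, in a uniformly random order. This gives a path $z=z_0,\dots,z_N$ whose endpoint is uniform. The law of $z_i$ is at most $N+1$ times the product measure that resamples each spin with probability $i/N$. Under that product measure, $H$ has mean $(1-i/N)^pH(z)+O(\sqrt N)$. By \eqref{e:lip} and the bounded differences inequality \cite[Theorem 6.7]{BLM13}, it falls below its mean by $u$ with probability at most $e^{-u^2/(2C_pN)}$. So with probability $1-o(1)$, uniformly in $z$, we have $H\ge\min(H(z),0)-N^{2/3}$ along the path. Then all conductances on the path are at least $e^{-CN^{2/3}}m(z)$.

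Let $F$ have median $0$ under the uniform measure. With probability at least $1/4$, the path has the above property and $|F(z)|\le|F(z)-F(z_N)|$. Hence
\[
m(z)F(z)^2\le4Ne^{CN^{2/3}}\sum_i\mathsf E\big[c(z_{i-1},z_i)(F(z_i)-F(z_{i-1}))^2\big].
\]
When $z$ is uniform, each step that moves crosses a uniform edge. Summing over $z$ gives $\sum mF^2\le e^{CN^{2/3}}\cE(F)$.
\end{proof}

Let $|m|=\sum m$ and $\bar m=m/|m|$. In probability, $m(o)\to1$ and $|m|/|\Sigma|\to1$. By Lemmas~\ref{l:land}(iii) and~\ref{l:gap},
\begin{equation}\label{e:scales}
\Psi/|m|\ \ll\ \kappa\ \ll\ \mathrm{gap}/N .
\end{equation}

\subsection{Proof of Theorem~\ref{t:clock}}
Let $\phi$ be the lowest eigenvalue of $m^{-1}(L+\lambda w)$ on $L^2(\bar m)$. By \eqref{e:basic} and \eqref{e:scales}, $\bar m(f)=1-\Psi/(\kappa|m|)\to1$. Using $f$ as a test function gives $\phi\le(1+o(1))\Psi/|m|$.

Let $F$ be the corresponding eigenfunction, with $\bar m(F)=1$. Then $\sum m(1-F)^2\le\cE(F)/\mathrm{gap}$ and $\cE(F)\le\phi\sum mF^2$, so $F\to1$ in $L^2(\bar m)$. Using $F$ in \eqref{e:Psi} gives $\Psi\le(1+\kappa/\mathrm{gap})\phi\sum mF^2$. Hence $\phi\sim\Psi/|m|$. The same holds at $\theta\lambda$, and all other eigenvalues are at least the gap.

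By Lemma~\ref{l:var} and \eqref{e:Phi}, for $t>0$ the Feynman--Kac operator
\[
\exp\big(-t\,r_N\,m^{-1}(L+\theta\lambda w)\big)
\]
differs in norm by $o(1)$ from $e^{-t\Phi(\theta)}$ times the projection onto constants. Composing such operators, we see that the joint Laplace transforms of the increments of $\lambda A_N(t\,r_N)$ converge to those of the subordinator with exponent $\Phi$. The convergence holds in $L^2(\bar m)$ as a function of the starting point. By sign symmetry it holds at $o$ in probability. For nondecreasing processes with such a limit, convergence of the finite-dimensional distributions implies $M_1$-convergence \cite[Chapter 12]{Whi02}. \qed

\subsection{Proof of Theorem~\ref{t:aging}}
We first compute the correlation function at exponential times, and then remove the randomization. Throughout, $o(1)$ means convergence to $0$ in probability. Let $\tilde G_\lambda=(L+\lambda w)^{-1}$. The law of $X$ started at $z$, at an independent exponential time of rate $\lambda$, is $\nu^\lambda_z=\lambda\tilde G_\lambda(z,\cdot)w$.

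\emph{Step 1: the position at an exponential time.} The measure $\kappa G(z,\cdot)m$ is the law of $Y$ at an exponential time of rate $\kappa$. By \eqref{e:scales}, it is within $o(1)$ of $\bar m$ in total variation, uniformly over $z$ with $m(z)\ge1/2$. Since $V=Gq$ and $q$ is concentrated on good points, $\kappa mV/\Psi$ is also within $o(1)$ of $\bar m$.

The equation $(L+\lambda w)f=\kappa mV$ says that $q=\sum_z\kappa m(z)V(z)\nu_z^\lambda$. So $\sum_z\bar m(z)\nu_z^\lambda$ is within $o(1)$ of $q/\Psi$. Next, the resolvent identity gives
\[
\nu_z^\lambda=\lambda G_\lambda(z,\cdot)w+\sum_{z'}\kappa G_\lambda(z,z')m(z')\,\nu^\lambda_{z'} .
\]
As $G_\lambda\le G$, we conclude that, uniformly over sets $\Lambda\subset\Sigma$ and over $z$ with $m(z)\ge1/2$,
\begin{equation}\label{e:nu}
0\le\nu_z^\lambda(\Lambda)-\sum_{z'\in\Lambda}G_\lambda(z,z')\lambda w(z')\le q(\Lambda)/\Psi+o(1).
\end{equation}
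The sum is at most $V(z)$. Moreover $V(o)=o(1)$, by sign symmetry and $\bar m(V)=o(1)$. With \eqref{e:indep}, this shows that for every fixed $\theta$
\begin{equation}\label{e:pos}
\big\|\nu_o^{\theta\lambda}-k(\theta\lambda)/S(\theta\lambda)\big\|_1=o(1).
\end{equation}

\emph{Step 2: the double Laplace transform.} Let $\Lambda_x=\{|R(\cdot,x)|\ge\rho\}$, which contains $D_x$. At most $2\cdot4^Ne^{-\varepsilon^2N/2}$ pairs have $|R|\ge\varepsilon$. By \eqref{e:kq} and \eqref{e:mom},
\[
\EE\Big[\sum_xk_x\,q(\Lambda_x\setminus\widehat D_x);\ \Omega_0\Big]\le4^Ne^{-NE^2-\varepsilon^2N/2+C\delta N}=o(S_*^2).
\]
Also $q(\widehat D_x)\le e^{2\delta N}$ on $\Omega_0$. So $q(\Lambda_x)/\Psi=o(1)$ on average over $x$ with weights $k/S$.

Apply \eqref{e:nu} with $z=x$ and $\Lambda=\Lambda_x$. The part of the sum outside $D_x$ is at most $v_x$, and the part inside is given by Lemma~\ref{l:trap}(d). All of this also holds at $\theta\lambda$, and the weights $k(\theta\lambda)$ for different fixed $\theta$ are comparable. By \eqref{e:indep},
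\begin{equation}\label{e:stay}
\nu_x^{\theta\lambda}(\Lambda_x)\ \text{ and }\ \nu_x^{\theta\lambda}(D_x)\quad\text{both equal}\quad\frac{\theta U_x}{1+\theta U_x},
\end{equation}
up to errors whose absolute values have average $o(1)$ under any of these weights.

For $\theta_1\ne\theta_2$ we have
\[
k_x(\theta_1\lambda)\,\frac{\theta_2U_x}{1+\theta_2U_x}=\frac{\theta_2k_x(\theta_1\lambda)-\theta_1k_x(\theta_2\lambda)}{\theta_2-\theta_1}.
\]
By the Markov property, \eqref{e:pos}, \eqref{e:stay} and \eqref{e:Phi},
\begin{equation}\label{e:laplace}
\iint\theta_1\theta_2e^{-\theta_1t-\theta_2s}\,C_N^{\gamma_N}(t,s)\,dt\,ds\ \longrightarrow\ \frac{\theta_2\Phi(\theta_1)-\theta_1\Phi(\theta_2)}{(\theta_2-\theta_1)\Phi(\theta_1)} .
\end{equation}
By the standard formula for the overshoot \cite{Ber99}, the right side is the same transform of the probability that the range of a subordinator with exponent $\Phi$ misses $[t,t+s]$. This probability is continuous in $(t,s)$. For $\Phi(\theta)=\theta^\alpha$ it equals $\Asl_\alpha(t/(t+s))$.

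\emph{Step 3: equicontinuity.} Let $\mathsf P_s$ be the transition kernel of $X$ over time $s/\lambda$. Fix $\theta>1$ and a regular point $x$. Join $x$ to each point of $D_x^+$ by a geodesic and average with weights $w$. This gives, for every $F$,
\[
F(x)^2\le\frac{2+o(1)}{Z_x}\sum wF^2+e^{-c\eta N}\cE(F).
\]
Hence $\tilde G_{\theta\lambda}(x,x)\le3/(\theta\lambda Z_x)$. In terms of the spectral representation $\mathsf P_s(x,x)/w(x)=\int e^{-su}n(du)$, this says that $\int(\theta+u)^{-1}n(du)\le3/(\theta Z_x)$. So for $s\ge1/\theta$,
\[
\Big(\sum_{z\in D_x}|\partial_s\mathsf P_s(x,z)|\Big)^2\le Z_x\sum_z\frac{(\partial_s\mathsf P_s(x,z))^2}{w(z)}=Z_x\int u^2e^{-2su}n(du)\le C\theta^2 .
\]
For some $s\in[1/\theta,2/\theta]$ we have $\mathsf P_s(x,D_x^c)\le C\nu_x^{\theta\lambda}(D_x^c)$. The semigroup contracts $\ell^1$, so
\begin{equation}\label{e:modulus}
\sup_{s\ge2/\theta,\ 0\le h'\le h}\big\|\mathsf P_{s+h'}(x,\cdot)-\mathsf P_s(x,\cdot)\big\|_1\le C\theta h+C\nu_x^{\theta\lambda}(D_x^c).
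\end{equation}

By \eqref{e:pos} and \eqref{e:stay}, the average of $\nu_x^{\theta\lambda}(D_x^c)$ under $\nu_o^\lambda$ tends to $(\Phi(\theta)-1)/(\theta-1)$, which vanishes as $\theta\to\infty$. Now $\nu_o^\lambda=\int e^{-t}\mathsf P_t(o,\cdot)\,dt$. Therefore, given any finite family of time intervals, we can take $\theta$ large and then $h$ small so that the following holds with high probability: each interval contains a time $t$ at which the left side of \eqref{e:modulus} has arbitrarily small average under $\mathsf P_t(o,\cdot)$.

Using one interval close to $0$ shows that $t\mapsto\mathsf P_t(o,\cdot)$ is asymptotically equicontinuous in $\ell^1$ on $[t_0,\infty)$, for each $t_0>0$. Using this fact and a fine grid of intervals then shows that
\[
C_N^{\gamma_N}(t,s)=\sum_x\mathsf P_t(o,x)\,\mathsf P_s(x,\Lambda_x)
\]
is asymptotically equicontinuous on compact subsets of $(0,\infty)^2$, in probability. By \eqref{e:laplace} and the uniqueness of Laplace transforms, $C_N^{\gamma_N}$ converges in probability, locally uniformly, to the function identified in Step 2.

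This proves the Remark. For $\gamma_N\in I_N$ we have $\Phi(\theta)=\theta^\alpha$ with $\alpha=\lim\alpha_N(\gamma_N)$. Since every subsequence of every such sequence has a further subsequence of this kind, Theorem~\ref{t:aging} follows. \qed

\end{document}
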